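# Dimensional reduction and the exact near-critical law of the divisible sandpile in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the scaling limit of the odometer of the divisible sandpile on $\mathbb Z^2$ and $\mathbb Z^3$ as the density increases to its critical value. The limit is a universal non-Gaussian field, and we compute its law on every subspace of codimension two. In the plane, the odometer at a point is asymptotically exponential. In three dimensions, the odometer along a line converges to the Ferrari–Spohn diffusion. The same results hold for the parking and particle–hole models, and they give exact critical amplitudes. The mechanism is Parisi–Sourlas dimensional reduction, of which we give a short proof without supersymmetry.

## 1. Introduction

### 1.1 The problem and previous results

In the divisible sandpile of Levine and Peres [LP], each site $x\in\mathbb Z^d$ starts with a real mass $s(x)$. A site with mass above $1$ keeps mass $1$ and divides the excess equally among its neighbours. The *odometer* $u(x)$ is the total mass that $x$ emits.

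For i.i.d. masses of mean $1-\delta$ and finite positive variance, $u$ is finite if $\delta>0$ and infinite if $\delta=0$ [LMPU]; see [BPS] for general graphs. We ask what $u$ looks like as $\delta\downarrow0$. The best previous results are of three kinds.

1. **The torus.** On a torus with exactly critical total mass, the odometer is a linear function of the masses up to an additive constant [LMPU]. Modulo constants, it converges to a Gaussian field. Cipriani, Hazra and Ruszel [CHR] proved this for i.i.d. masses. Cipriani, de Graaff and Ruszel [CGR] proved it for correlated Gaussian masses. The constraint $u\ge0$, which makes the sandpile nonlinear, plays no part in these limits.

2. **Finite time at criticality.** On $\mathbb Z^d$ with $d\le3$ and $\delta=0$, Bou-Rabee and Panagiotis [BP1, Theorem 1.3] proved that the rescaled finite-time odometer converges to the value of a Brownian optimal stopping problem. The law of this value is not explicit.

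3. **Orders of magnitude near criticality.** For the parking model, the particle analogue of the sandpile, Damron, Gravner, Junge, Lyu and Sivakoff [DGJLS, Open Question 2] asked how the mean odometer diverges as $\delta\downarrow0$. Bou-Rabee and Panagiotis [BP2, Theorem 1.7] answered this up to multiplicative constants, by comparison with the divisible sandpile. The order is $\delta^{-1}$ for $d=2$ and $\delta^{-1/3}$ for $d=3$.

We obtain the near-critical scaling limit, explicit limit laws and exact constants. To our knowledge, all three are new for both models.

### 1.2 Results

Throughout, $d\in\{2,3\}$ and $\sigma>0$ are fixed, and
$$\alpha=2-\tfrac d2,\qquad L=(\sigma/\delta)^{2/d},\qquad s=1-\delta+\sigma\zeta_L .$$
Here $\zeta_L$ is a centred stationary random field on $\mathbb Z^d$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$, and $|\cdot|_2$ for the norm of $\ell^2$ or $L^2(\mathbb R^d)$. We assume:

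- **(H1)** For each $p<\infty$ there is $C_p$ such that $\|\sum_x f(x)\zeta_L(x)\|_p\le C_p|f|_2$ for all $L$ and all finitely supported $f$.
- **(H2)** For each $\theta\in C_c^\infty(\mathbb R^d)$, we have $L^{-d/2}\sum_x\theta(x/L)\zeta_L(x)\Rightarrow\mathcal N(0,|\theta|_2^2)$ as $L\to\infty$.

Both hold for i.i.d. masses whose variance tends to $\sigma^2$ and whose moments of each order stay bounded. This follows from the Marcinkiewicz–Zygmund inequality and Lyapunov's theorem. Both also hold for stationary Gaussian masses with a summable covariance $K$ and $\sum_xK(x)=\sigma^2$, the class considered in [CGR, Section 4.2].

Let $-\omega=-2.338\ldots$ be the largest zero of the Airy function $\mathrm{Ai}$.

**Theorem 1 (exact laws).** *As $\delta\downarrow0$, the following hold. The limits in law come with convergence of all moments.*

*(i) If $d=2$, then $\pi\delta\,u(0)/\sigma^2$ converges in law to an exponential variable of mean one, and*
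$$\mathbb E u(0)\sim\frac{\sigma^2}{\pi\delta}.$$

*(ii) If $d=3$, then $\big(\frac{4\pi^2\delta}{27\sigma^4}\big)^{1/3}u(0)$ converges to the law with density $\mathrm{Ai}(h-\omega)^2/\mathrm{Ai}'(-\omega)^2$ on $(0,\infty)$, and*
$$\mathbb E u(0)\sim\omega\Big(\frac{2\sigma^4}{\pi^2\delta}\Big)^{1/3}.$$

*(iii) The mean number of steps that a simple random walk from $0$ needs to reach a site that never topples is asymptotic to $\frac{4-d}{d}\,\delta^{-1}\mathbb Eu(0)$.*

Theorem 1 follows from a result about the whole field, in which we also allow dissipation. Put $\Delta_1f(x)=\sum_{y\sim x}(f(y)-f(x))$. For $f:\mathbb Z^d\to\mathbb R$ and $m\ge0$, let $v[f;m]$ be the increasing limit of
$$v_0=0,\qquad v_{n+1}(x)=\frac1{2d+m}\Big(f(x)+\sum_{y\sim x}v_n(y)\Big)^+ .$$
This is the mass sent to each neighbour when the initial mass is $1+f$ and a fraction $m/(2d+m)$ of each toppled excess is lost. We abbreviate $v[f]=v[f;0]$, so that $u=2d\,v[s-1]$.

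By induction, $v[f;m]$ lies below every $w\ge0$ with $(m-\Delta_1)w\ge f$. This is the *least action principle*. When $v=v[f;m]$ is finite, it satisfies
$$v\ge0,\qquad (m-\Delta_1)v\ge f,\qquad (m-\Delta_1)v=f\ \text{ on }\{v>0\}.\tag{1}$$
Hence $v[f;m]$ is nondecreasing, convex and positively homogeneous in $f$, and nonincreasing in $m$.

Suppose that either $b>0$ and $a\in\mathbb R$, or $b=0$ and $a>0$. Define
$$V_L^{a,b}(x)=L^{-\alpha}\,v\big[\zeta_L-aL^{-d/2};\,bL^{-2}\big](Lx),\qquad x\in L^{-1}\mathbb Z^d,$$
and interpolate multilinearly. In particular,
$$u(x)=2d\,\sigma L^\alpha\, V_L^{1,0}(x/L).\tag{2}$$

**Theorem 2 (scaling limit and dimensional reduction).** *As $L\to\infty$, $V_L^{a,b}$ converges in law, locally uniformly, to a continuous stationary isotropic field $U=U^{a,b}$. All moments of $V_L^{a,b}(0)$ converge. The law of $U$ depends only on $(d,a,b)$. For a white noise $\xi$ on $\mathbb R^d$, it satisfies*
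$$U\ge0,\qquad (b-\Delta)U\ge\xi-a,\qquad (b-\Delta)U=\xi-a\ \text{ on }\{U>0\}.\tag{3}$$

*(i) If $d=2$, then $U(0)$ has density proportional to $e^{-4\pi(ah+bh^2/2)}$ on $(0,\infty)$.*

*(ii) If $d=3$, consider the operator*
$$\mathcal H=-\frac1{8\pi}\frac{d^2}{dh^2}+4\pi\Big(ah+\frac b2h^2\Big)$$
*on $L^2(0,\infty)$, with a Dirichlet condition at $0$. Let $\psi>0$ be its normalised ground state and $E$ its lowest eigenvalue. Then $t\mapsto U(0,0,t)$ is the stationary Markov process with marginal $\psi^2dh$ and semigroup $\psi^{-1}e^{-t(\mathcal H-E)}\psi$.*

For $b=0$ we have $\psi(h)\propto\mathrm{Ai}(\kappa h-\omega)$, where $\kappa=(32\pi^2a)^{1/3}$. So along any line, $U$ has the law of $\kappa^{-1}X_{\kappa^2t/(4\pi)}$, where $X$ is the stationary Ferrari–Spohn diffusion [FS]:
$$dX_t=\frac{\mathrm{Ai}'(X_t-\omega)}{\mathrm{Ai}(X_t-\omega)}\,dt+dB_t .$$
The case $a=0$ is the sandpile at exactly critical density with weak dissipation. There $U(0)$ is half-normal for $d=2$ and Maxwellian for $d=3$.

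We next consider particles. Let $(\eta(x))_{x\in\mathbb Z^d}$ be i.i.d. integers of mean $-\delta$. Site $x$ starts with $\eta(x)^+$ particles and $\eta(x)^-$ holes. Particles perform independent discrete-time simple random walks. A particle that finds an unfilled hole fills it and stops. Let $N(x)$ be the total number of steps taken from $x$.

**Theorem 3 (parking and particle–hole models).** *Suppose that $\operatorname{Var}\eta(0)\to\sigma^2$ and that each moment of $\eta(0)$ stays bounded as $\delta\downarrow0$. Let $u$ be the odometer of the divisible sandpile $s=1+\eta$. For each $q<\infty$ and all sufficiently small $\delta$,*
$$\Big\|\max_{|x|_\infty\le L}|N(x)-u(x)|\Big\|_q\le C_qL^{\alpha-1/16}.$$
*Consequently Theorem 1(i),(ii) hold for $N$, and $N(L\,\cdot)/(2d\sigma L^\alpha)$ converges in law to $U^{1,0}$.*

In the model of [DGJLS], each site has a car with probability $p$ and a parking spot otherwise. As $p\uparrow\frac12$ we obtain
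$$\mathbb EN(0)\sim\frac1{\pi(1-2p)}\quad\text{on }\mathbb Z^2,\qquad \mathbb EN(0)\sim\omega\Big(\frac2{\pi^2(1-2p)}\Big)^{1/3}\quad\text{on }\mathbb Z^3 .$$

### 1.3 Method

Problem (3) describes the ground state of an elastic surface in a random field, above a hard wall. Parisi and Sourlas [PS] predicted that random-field ground states in dimension $d$ restrict to thermal Gibbs measures in dimension $d-2$. Rigorous versions for smooth potentials are due to Klein, Landau and Perez [KLP] and to Albeverio, De Vecchi and Gubinelli [ADG1, ADG2]. Our starting observation is that the least action principle makes the sandpile a convex problem of this kind, with the wall as potential.

Section 2 proves the reduction for smooth convex potentials. Section 3 passes to a hard wall, uniformly in the lattice spacing. Section 4 proves the scaling limit and removes the dissipation by a multiscale comparison. Section 5 computes the laws, and Section 6 treats particles.

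### 1.4 Notation

For $\varepsilon\in[0,1]^d$ let
$$\Delta_\varepsilon f(x)=\sum_i\varepsilon_i^{-2}\big(f(x+\varepsilon_ie_i)-2f(x)+f(x-\varepsilon_ie_i)\big),$$
where the $i$th term means $\partial_i^2f$ if $\varepsilon_i=0$. A scalar $\varepsilon$ stands for $(\varepsilon,\dots,\varepsilon)$. The operator $\Delta_\varepsilon$ generates a centred Lévy process $Y_t$ with $\mathbb E|Y_t|^2=2dt$. Its resolvent is
$$R_c^\varepsilon f(x)=\int_0^\infty e^{-ct}\,\mathbb Ef(x+Y_t)\,dt .$$

For $b>0$ put $\rho(x)=\rho_b(x)=(2d+b|x|^2)^{1/2}$ and $\|f\|_\rho=\sup|f|/\rho$. Then $\Delta_\varepsilon\rho\le\frac b2\rho$, and Jensen's inequality gives $\rho\le\mathbb E\rho(\cdot+Y_t)\le e^{bt/2}\rho$. Therefore
$$\|R_c^\varepsilon f\|_\rho\le\frac{\|f\|_\rho}{c-b/2}\quad(c\ge b),\qquad \rho\le bR_b^\varepsilon\rho\le2\rho.\tag{4}$$
Let $\bar{\mathcal X}$ be the Banach space of continuous functions with $\|f\|_\rho<\infty$. Let $\mathcal X$ be the closure of $C_c^\infty$ in it, which consists of the continuous functions that are $o(|x|)$ at infinity.

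We use the following form of Kolmogorov's criterion.

**(K)** Suppose that a family of continuous random fields satisfies $\|\varphi(x)\|_p\le C$ and $\|\varphi(x)-\varphi(y)\|_p\le C|x-y|^{1/4}$ for some $p>4d$. Then its suprema over unit cubes are bounded in $L^p$, and the family is tight in $\mathcal X$.

Growth at infinity is controlled here by a union bound over unit cubes. We also use that a stationary integrable field on $\mathbb Z^d$ almost surely has polynomial growth.

## 2. Dimensional reduction without supersymmetry

**Proposition 4.** *Let $H:\mathbb R^n\to\mathbb R$ be smooth, with $bI\le\nabla^2H\le BI$ for some $0<b<B$. Let $\xi$ be an $\mathbb R^n$-valued white noise on $\mathbb R^2$. The equation*
$$-\Delta\Phi+\nabla H(\Phi)=\xi\tag{5}$$
*has a unique continuous solution of at most linear growth. The vector $\Phi(0)$ has density proportional to $e^{-4\pi H}$.*

The formula for the law is a special case of a theorem of [ADG1]. Its authors remark that an elementary, non-supersymmetric proof seemed to be available only in the Gaussian case. We give such a proof. Its key step, identity (8), is a Ward identity of the Parisi–Sourlas supersymmetry, which we derive from translation invariance and a commutator. We use standard properties of the Malliavin derivative $D$ [Nu, Chapter 1].

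*Proof.* **Step 1: the solution and its derivative.** Let $g_c$ be the Green function of $c-\Delta$ on $\mathbb R^2$. It is positive, lies in $L^2$, decays exponentially and has mass $1/c$. The function $g_c(y)+\frac1{2\pi}\log|y|$ is continuous.

Put $J(h)=Bh-\nabla H(h)$ and $Q=\nabla J$, so that $0\le Q\le(B-b)I$. Equation (5) is equivalent to
$$\Phi=g_B*\xi+g_B*J(\Phi).$$
By (K), $g_B*\xi$ has a version with components in $\mathcal X$. By (4), the right side is a contraction for $\|\cdot\|_\rho$. This gives existence and uniqueness, and shows that the map $\xi\mapsto\Phi$ commutes with translations. By stationarity, the Picard iterates $\Phi_k(x)$ started from $0$ also converge in $L^2(\mathbb P)$.

By the chain rule, $D_y\Phi_k(x)$ is the kernel of
$$\sum_{j<k}g_B\,Q(\Phi_{k-1})\,g_B\cdots Q(\Phi_{k-j})\,g_B ,$$
where $g_B$ acts by convolution and $Q$ by multiplication. The $j$th term is bounded by $(B-b)^jg_B^{*(j+1)}(x-y)$, and these bounds sum to $g_b(x-y)$. By dominated convergence and closedness of $D$, we get $\Phi(x)\in\mathbb D^{1,2}$ and
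$$D_y\Phi(x)=G(x,y),\qquad |G(x,y)|\le g_b(x-y).$$
Here $G$ is the inverse of the self-adjoint operator $A=-\Delta+\nabla^2H(\Phi)\ge b$. It maps $L^2$ to the Sobolev space $W^{2,2}\subset C(\mathbb R^2;\mathbb R^n)$, with a deterministic bound on its norm.

Fix $f\in C_c^\infty(\mathbb R^n)$ and $\theta\in C_c^\infty(\mathbb R^2;\mathbb R^n)$. Set $F=f(\Phi(0))$ and $Z=\langle\Phi,\theta\rangle$. Then
$$DZ=G\theta,\qquad \langle DF,w\rangle=\nabla f(\Phi(0))\cdot(Gw)(0)\quad(w\in L^2).\tag{6}$$

**Step 2: translations.** We claim that, for $i=1,2$,
$$\mathbb E\big[F\langle\Phi,\partial_i\theta\rangle\big]=\mathbb E\langle DF,\partial_iDZ\rangle.\tag{7}$$
Write the chaos expansions $F=\sum I_k(f_k)$ and $Z=\sum I_k(z_k)$, with symmetric kernels. Let $T_tw=w(\cdot+te_i)$. Since $\xi\mapsto\Phi$ commutes with translations,
$$\mathbb E\big[F\langle\Phi,T_t\theta\rangle\big]=\sum_kk!\,\langle f_k,T_t^{\otimes k}z_k\rangle .$$
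Let $\partial_i^{(1)}$ act on the first variable of a kernel. Since $DZ\in L^2(\mathbb P;W^{1,2})$, the weak derivatives $\partial_i^{(1)}z_k$ exist, and
$$\sum_k k\,k!\,|\partial_i^{(1)}z_k|_2^2=\mathbb E|\partial_iDZ|_2^2<\infty,\qquad \sum_kk\,k!\,|f_k|_2^2=\mathbb E|DF|_2^2<\infty .$$
By symmetry, the $k$th term of the series has $t$-derivative $k\,k!\,\langle f_k,T_t^{\otimes k}\partial_i^{(1)}z_k\rangle$. By Cauchy–Schwarz, these derivatives are summable uniformly in $t$. At $t=0$ their sum is the right side of (7), which proves the claim.

**Step 3: a commutator.** Let $w=G\theta$. Both $w$ and $\Delta w=\nabla^2H(\Phi)w-\theta$ decay exponentially, and $\nabla w\in L^2$. Hence $x_iw\in W^{2,2}$, and
$$A(x_iw)=x_i\theta-2\partial_iw .$$
Apply $G$ and evaluate at the origin, where $x_iw$ vanishes. This gives $(G\partial_iG\theta)(0)=\frac12G(x_i\theta)(0)$. Put $\chi=\mathbb E\,DF\in L^2$. By (6) and (7),
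$$\mathbb E\big[F\langle\Phi,\partial_i\theta\rangle\big]=\tfrac12\langle\chi,x_i\theta\rangle.\tag{8}$$

**Step 4: the law at the origin.** Test (5) against $\theta$, multiply by $F$ and take expectations. Gaussian integration by parts gives $\mathbb E[F\xi(\theta)]=\langle\chi,\theta\rangle$. For the Laplacian term, apply (8) to $\partial_i\theta$. We obtain
$$\mathbb E\big[F\langle\nabla H(\Phi),\theta\rangle\big]=\Big\langle\chi,\ \theta+\tfrac12\sum_{i=1}^2x_i\partial_i\theta\Big\rangle=\tfrac12\sum_{i=1}^2\langle\chi,\partial_i(x_i\theta)\rangle.\tag{9}$$
The last equality holds because the dimension is two.

The identity $G=g_B+g_BQ(\Phi)G$ gives
$$\chi=g_B\,\mathbb E\nabla f(\Phi(0))+g_B*\mathbb E[Q(\Phi)DF].$$
The last term is a convolution of two $L^2$ functions, so it is continuous. Thus $\chi(y)$ equals $-\frac1{2\pi}\log|y|\;\mathbb E\nabla f(\Phi(0))$ plus a continuous function.

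In (9), take $\theta$ to be a coordinate vector times a mollifier $\varrho_t(y)=t^{-2}\varrho(y/t)$, and let $t\to0$. The functions $\operatorname{div}(y\varrho_t)$ have integral zero, bounded $L^1$ norm and shrinking support. So the continuous part of $\chi$ contributes nothing in the limit. For the logarithm,
$$\frac12\int-\frac{\log|y|}{2\pi}\operatorname{div}(y\varrho_t)\,dy=\frac1{4\pi}\int\varrho_t=\frac1{4\pi}.$$
The function $x\mapsto\mathbb E[F\nabla H(\Phi(x))]$ is continuous, because $\Phi$ is continuous and bounded in $L^2(\mathbb P)$. We conclude that
$$4\pi\,\mathbb E\big[f(\Phi(0))\nabla H(\Phi(0))\big]=\mathbb E\nabla f(\Phi(0)).$$
If $\mu$ is the law of $\Phi(0)$, this says that the distribution $e^{4\pi H}\mu$ has zero gradient. It is therefore a constant. ∎

## 3. From a smooth potential to a hard wall

Fix $b>0$. Fix a smooth function $\beta$ with $-1\le\beta'\le0$ and $\beta(t)\ge-t-1$, which vanishes on $[0,\infty)$ and is positive on $(-\infty,0)$. The next lemma is the classical penalty method, made uniform in $\varepsilon$.

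**Lemma 5.** *For $\varepsilon\in[0,1]^d$, $\lambda\ge1$ and $\varphi\in\mathcal X$, there is a unique $U=S(\varepsilon,\lambda,\varphi)\in\mathcal X$ with*
$$U=\varphi+R_b^\varepsilon\,\beta(\lambda U).$$
*It converges in $\mathcal X$ as $\lambda\to\infty$, to a limit $S(\varepsilon,\infty,\varphi)$. For each $\lambda\in[1,\infty]$, the map $S$ is continuous in $(\varepsilon,\varphi)$. The function $U=S(\varepsilon,\infty,\varphi)$ satisfies*
$$U\ge0,\qquad(b-\Delta_\varepsilon)(U-\varphi)\ge0,\quad\text{with equality on }\{U>0\}.\tag{10}$$
*This holds in distributions, and pointwise if all $\varepsilon_i>0$.*

*Proof.* Put $w=U-\varphi$. By the resolvent identity, the equation is equivalent to
$$w=\mathcal Tw:=R^\varepsilon_{b+\lambda}\big[\lambda w+\beta(\lambda(\varphi+w))\big].$$
The bracket is nondecreasing and $\lambda$-Lipschitz in $w$. By (4), $\mathcal T$ is an order-preserving contraction of both $\mathcal X$ and $\bar{\mathcal X}$, with constant $\lambda/(\lambda+b/2)$. This gives existence and uniqueness.

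The map $\varepsilon\mapsto R^\varepsilon_{b+\lambda}f$ is continuous for $f\in C_c^\infty$, hence for $f\in\mathcal X$. So for finite $\lambda$ the fixed point is continuous in $(\varepsilon,\varphi)$.

We also get a comparison principle. Suppose that $w'=R_b^\varepsilon f$ with $f\in\bar{\mathcal X}$ and $f\ge\beta(\lambda(\varphi+w'))$. Then $w'\ge\mathcal Tw'$, and iteration gives $w'\ge w$. Call such a $w'$ a supersolution. Subsolutions are defined by the reverse inequality, and lie below $w$.

Let $\tilde w$ be the solution for another function $\tilde\varphi$, and let $c=\|\varphi-\tilde\varphi\|_\rho$. By (4), $\tilde w+cbR_b^\varepsilon\rho$ is a supersolution for $\varphi$. The same holds with the roles exchanged, so
$$\|S(\varepsilon,\lambda,\varphi)-S(\varepsilon,\lambda,\tilde\varphi)\|_\rho\le3\|\varphi-\tilde\varphi\|_\rho.\tag{11}$$

Now let $\varphi\in C_c^\infty$ and $M=1+\sup_{\varepsilon,x}|(b-\Delta_\varepsilon)\varphi(x)|$. Since $\beta(-M)\ge M-1$, the function $-\varphi-M/\lambda$ is a subsolution. Thus $\varphi+w+M/\lambda\ge0$. It follows that $w+M/\lambda$ is a supersolution for every penalty parameter $\lambda'$. Hence
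$$|S(\varepsilon,\lambda,\varphi)-S(\varepsilon,\lambda',\varphi)|\le M/\min(\lambda,\lambda').$$
So $S(\varepsilon,\lambda,\varphi)$ converges to a nonnegative limit, uniformly in $\varepsilon$. By (11), the same holds for every $\varphi\in\mathcal X$, and the limit is continuous in $(\varepsilon,\varphi)$.

Finally, write $U_\lambda=S(\varepsilon,\lambda,\varphi)$. Then $(b-\Delta_\varepsilon)(U_\lambda-\varphi)=\beta(\lambda U_\lambda)\ge0$. On any compact subset of $\{U_\infty>0\}$, the right side vanishes for large $\lambda$. This proves (10). ∎

## 4. The scaling limit

### 4.1 Lattice estimates

Let $\Gamma_m$ be the Green function of $m-\Delta_1$ on $\mathbb Z^d$. It decays exponentially, and $m\Gamma_m$ is a probability kernel. Its Fourier transform is comparable to $(m+|k|^2)^{-1}$ on $[-\pi,\pi]^d$. For $m=R^{-2}$ and $R\ge1$, Plancherel's theorem and the bound $|e^{ik\cdot x}-1|^2\le C(|k||x|)^{1/2}$ give
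$$|\Gamma_m|_2\le CR^\alpha,\qquad|\Gamma_m(\cdot+x)-\Gamma_m|_2\le CR^\alpha\Big(\frac{|x|}R\Big)^{1/4},\qquad|\nabla\Gamma_m|_2^2\le C\log(2R).\tag{12}$$
Here $|\nabla f(y)|^2=\sum_{x\sim y}(f(x)-f(y))^2$.

For a stationary field $f$, put
$$[f]_{p,R}=\Big\|\max_{|x|_\infty\le R}|f(x)|\Big\|_p .$$
By Minkowski's inequality, convolution with a probability kernel does not increase this norm. By (H1), (12) and (K),
$$[\Gamma_{R^{-2}}*\zeta_L]_{p,R}\le C_pR^\alpha\qquad\text{for all }R\ge1\text{ and all }L.\tag{13}$$

For any stationary integrable $f$, any $p\ge4$ and $m=R^{-2}\le1$, we also have
$$\big[v[f;m]\big]_{p,R}\le C_p\,[\Gamma_m*f]_{p,R}.\tag{14}$$
To see this, put $\varphi=\Gamma_m*f$ and $c=\sup|\varphi|/\rho_m$. Since $(m-\Delta_1)\rho_m\ge0$, least action gives $v[f;m]\le\varphi+c\rho_m\le2c\rho_m$. Covering $\mathbb Z^d$ by boxes of radius $R$ gives
$$\mathbb Ec^p\le C\sum_{j\in\mathbb Z^d}(1+|j|)^{-p}\,[\varphi]_{p,R}^p,$$
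and (14) follows.

**Lemma 6 (maximum principle).** *Suppose that $(m-\Delta_1)z\le f$ on $\{z>0\}$.*

*(a) If $m>0$ and $z,f$ have polynomial growth, then $z\le\Gamma_m*f^+$.*

*(b) If $m=0$, $z$ is stationary and integrable, and $f$ is a negative constant, then $z\le0$ almost surely.*

*Proof.* At every site, $(m-\Delta_1)z^+\le f\,1_{\{z>0\}}$. For (a), convolve with $\Gamma_m$. For (b), take expectations to get $0\le f\,\mathbb P(z(0)>0)$. ∎

The next lemma removes the dissipation one scale at a time, at the price of a small decrease in density.

**Lemma 7.** *Let $q,r\ge2$, $0\le\nu<2-2/r$ and $\ell\ge1$. Let $f$ be stationary and integrable, with*
$$[\Gamma_{R^{-2}}*f]_{rq,R}\le M(R/\ell)^\nu\qquad\text{for all }R\ge\ell .$$
*Then, for all constants $c\ge0$ and $\gamma>0$,*
$$\Big[\big(v[f-c-\gamma]-v[f-c;\ell^{-2}]\big)^+\Big]_{q,\ell}\le C\,M^r(\gamma\ell^2)^{1-r},$$
*where $C$ depends only on $d,q,r,\nu$.*

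*Proof.* For $k\ge0$ put
$$m_k=4^{-k}\ell^{-2},\qquad\gamma_k=\frac\gamma{(k+1)(k+2)},\qquad w_k=v\Big[f-c-\sum_{j<k}\gamma_j;\ m_k\Big].$$
By (14) and monotonicity, $[w_k]_{rq,\ell}\le CM2^{k\nu}$.

Let $z_k=w_{k+1}-w_k$. Where $z_k>0$ we have $w_{k+1}>0$, so there (1) gives
$$(m_k-\Delta_1)z_k\le m_kw_{k+1}-\gamma_k .$$
Lemma 6(a) yields $z_k\le m_k\Gamma_{m_k}*(w_{k+1}-\gamma_k/m_k)^+$. Since $(w-t)^+\le w^rt^{1-r}$ for $w\ge0$ and $t>0$,
$$[z_k^+]_{q,\ell}\le(CM2^{k\nu})^r\,(\gamma_k4^k\ell^2)^{1-r}.$$
As $r\nu<2(r-1)$, these bounds sum to at most $CM^r(\gamma\ell^2)^{1-r}$.

In particular, the nonnegative sequence $w_k$ converges pointwise to a finite limit $w_\infty\le w_0+\sum_kz_k^+$. Passing to the limit in (1) gives $-\Delta_1w_\infty\ge f-c-\gamma$. By least action, $v[f-c-\gamma]\le w_\infty$. ∎

### 4.2 Convergence for $b>0$

Let $\varphi_L$ be the multilinear interpolation of $x\mapsto L^{-\alpha}(\Gamma_{bL^{-2}}*\zeta_L)(Lx)$. By (H1), (12) and (K), these fields are tight in $\mathcal X$. For $\theta\in C_c^\infty$,
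$$L^{-d}\sum_{x\in L^{-1}\mathbb Z^d}\varphi_L(x)\,(b-\Delta_{1/L})\theta(x)=L^{-d/2}\sum_{x\in\mathbb Z^d}\theta(x/L)\zeta_L(x).$$
By (H2), for any subsequential limit $\varphi$ the distribution $\xi=(b-\Delta)\varphi$ is a white noise. The operator $b-\Delta$ is injective on tempered distributions. Hence $\varphi_L\Rightarrow\varphi=(b-\Delta)^{-1}\xi$. The same argument gives joint convergence for several values of $b$, with the same $\xi$.

Let $\tilde V=S(1/L,\infty,\varphi_L-a/b)$. By (10), its restriction to $L^{-1}\mathbb Z^d$ solves the rescaled problem (1). Least action gives $V_L^{a,b}\le\tilde V$ on the lattice. Lemma 6(a), applied to the difference, gives equality there. By Lemma 5 and the continuous mapping theorem,
$$V_L^{a,b}\Rightarrow U^{a,b}:=S(0,\infty,\varphi-a/b)$$
locally uniformly, and jointly for several values of $b$.

Property (3) follows from (10). By uniqueness, $S(0,\lambda,\cdot)$ commutes with the isometries of $\mathbb R^d$, so $U^{a,b}$ is stationary and isotropic. Finally, $V_L^{a,b}\le V_L^{0,b}+|a|/b$. So (13) and (14) bound all moments of $V_L^{a,b}(0)$, and the moments converge.

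### 4.3 Convergence for $b=0$

Write $[V]_q$ for the $L^q$ norm of $\sup_{[-1,1]^d}|V|$. Let $0<t\le a$ and $0<b\le1$. By (13), Lemma 7 applies to $f=\zeta_L$ with
$$r=3,\quad\nu=\alpha,\quad\ell=L/\sqrt b,\quad M=C\ell^\alpha,\quad\gamma=tL^{-d/2},\quad c=(a-t)L^{-d/2}.$$
Dividing its conclusion by $L^\alpha$, we get
$$\big[(V_L^{a,0}-V_L^{a-t,b})^+\big]_q\le Ct^{-2}b^{2-3\alpha/2}\le Ct^{-2}b^{1/2}.\tag{15}$$
Taking $t=a$ and $b=1$, and using (13) and (14), gives
$$\sup_L\,[V_L^{a,0}]_q<\infty\qquad(a>0,\ q<\infty).\tag{16}$$

For $t\le a/2$, convexity in $a$ gives
$$V_L^{a-t,b}-V_L^{a,b}\le\frac{2t}aV_L^{a/2,b}\le\frac{2t}aV_L^{a/2,0}.$$
Also $V_L^{a,b}\le V_L^{a,0}$. Choosing $t=b^{1/6}$ in (15), we obtain for small $b$
$$\sup_L\,[V_L^{a,0}-V_L^{a,b}]_q\le C_{a,q}\,b^{1/6}.\tag{17}$$
By stationarity, the same bound holds on any compact set, with a constant depending on the set.

By (17), joint convergence and Fatou's lemma, the fields $U^{a,b}$ are Cauchy in these norms as $b\downarrow0$. Call their limit $U^{a,0}$. It inherits stationarity, isotropy and (3). Since (17) is uniform in $L$, we have $V_L^{a,0}\Rightarrow U^{a,0}$. The moments converge by (16).

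## 5. The exact laws

Put
$$W_\lambda(h)=\int_h^\infty\beta(\lambda t)\,dt,\qquad P_\lambda(h)=ah+\tfrac b2h^2+W_\lambda(h).$$
Then $b\le P_\lambda''\le b+\lambda$. The function $W_\lambda$ vanishes on $[0,\infty)$, and it increases to $+\infty$ on $(-\infty,0)$ as $\lambda\to\infty$.

### 5.1 Proof of Theorem 2(i)

For $b>0$, the field $U_\lambda=S(0,\lambda,\varphi-a/b)$ solves $-\Delta U_\lambda+P_\lambda'(U_\lambda)=\xi$. By Proposition 4, $U_\lambda(0)$ has density proportional to $e^{-4\pi P_\lambda}$. Let $\lambda\to\infty$, using Lemma 5. For the case $b=0$, then let $b\downarrow0$, using Section 4.3. In both limits the densities converge by dominated convergence. ∎

### 5.2 Proof of Theorem 2(ii)

Assume first that $b>0$. As in [KLP, ADG2], we cut the extra direction down to finitely many degrees of freedom.

**Step 1: a ring of planes.** Fix a period $T\ge1$ and an integer $n\ge\max(3,T)$, and let $\epsilon=T/n$. Let $\xi_j$, $j\in\mathbb Z/n\mathbb Z$, be independent white noises on $\mathbb R^2$. Let $(\varphi_j)$ be the stationary solution of
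$$(b-\Delta)\varphi_j-\epsilon^{-2}(\varphi_{j+1}-2\varphi_j+\varphi_{j-1})=\epsilon^{-1/2}\xi_j .$$
Define $\varphi^{T,n}(x,j\epsilon)=\varphi_j(x)$, and interpolate linearly in the last coordinate. On $\mathbb R^2\times\epsilon\mathbb Z$, the covariance at displacement $(x,t)$ is
$$\frac1T\sum_{\substack{q\in(2\pi/T)\mathbb Z\\-\pi<q\epsilon\le\pi}}\ \int_{\mathbb R^2}\frac{e^{i(k\cdot x+qt)}}{(b+|k|^2+q_\epsilon^2)^2}\,\frac{dk}{(2\pi)^2},\qquad q_\epsilon=\frac2\epsilon\sin\frac{q\epsilon}2.\tag{18}$$
Since $|q_\epsilon|\ge2|q|/\pi$, the variances are bounded, and the variance of an increment is at most
$$C|(x,t)|^{1/2}\,\frac1T\sum_q(1+q^2)^{-3/4}\le C|(x,t)|^{1/2}.$$
So (K) applies, uniformly in $T$ and $n$. The covariances converge, and hence in $\mathcal X$
$$\varphi^{T,n}\Rightarrow\varphi^T\quad(n\to\infty),\qquad\varphi^T\Rightarrow\varphi\quad(T\to\infty).$$
Here $\varphi^T$ is the Gaussian field whose covariance is (18) with $q$ unrestricted and $q_\epsilon$ replaced by $q$.

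By uniqueness, the field $S((0,0,\epsilon),\lambda,\varphi^{T,n}-a/b)$ is $T$-periodic in the last coordinate. Its restrictions $h_j$ to the planes $t=j\epsilon$ solve
$$-\Delta h_j-\epsilon^{-2}(h_{j+1}-2h_j+h_{j-1})+P_\lambda'(h_j)=\epsilon^{-1/2}\xi_j .$$
This is equation (5) for $\Phi=\epsilon^{1/2}h$, with
$$H(\Phi)=\epsilon\sum_j\Big(\frac{(h_{j+1}-h_j)^2}{2\epsilon^2}+P_\lambda(h_j)\Big).$$
Apply Proposition 4 both with and without the term $W_\lambda$. It shows that the law of $(h_j(0))_j$ is the law of $(\varphi_j(0)-a/b)_j$, reweighted by $\exp(-4\pi\epsilon\sum_jW_\lambda(h_j))$ and normalised.

**Step 2: the continuum and the wall.** Let $n\to\infty$. The weights are bounded by one, and their Riemann sums converge. By Lemma 5, the restriction of $S(0,\lambda,\varphi^T-a/b)$ to the third axis has the law of
$$Z=\varphi^T(0,0,\cdot)-a/b\qquad\text{reweighted by}\qquad\exp\Big(-4\pi\int_0^TW_\lambda(Z_t)\,dt\Big).$$

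Integrating over $k$ shows that $Z$ has covariance $\frac1{4\pi T}\sum_q e^{iqt}/(b+q^2)$. Consider the measure on loops of duration $T$ with a Lebesgue-distributed starting point and a Brownian bridge of variance $1/(4\pi)$ per unit time. Comparing Fourier modes, the law of $Z$ is this measure weighted by $\exp(-4\pi\int_0^T(ah+\frac b2h^2)\,dt)$ and normalised.

Now let $\lambda\to\infty$. The restriction $h^T$ of $S(0,\infty,\varphi^T-a/b)$ to the axis has the law of $Z$ conditioned on $\min Z\ge0$. This event has positive probability, and it agrees almost surely with $\min Z>0$. The Feynman–Kac formula therefore gives, for bounded continuous $f_i$ and $0=t_1<\dots<t_k<T$,
$$\mathbb E\prod_if_i(h^T_{t_i})=\frac{\operatorname{Tr}\big(f_1e^{-(t_2-t_1)\mathcal H}f_2\cdots f_k\,e^{-(T-t_k)\mathcal H}\big)}{\operatorname{Tr}e^{-T\mathcal H}}.$$

**Step 3: infinite period.** The semigroup of $\mathcal H$ is trace class and its ground state is simple. So $e^{-T(\mathcal H-E)}$ converges in trace norm to the projection on $\psi$. Letting $T\to\infty$ and using Lemma 5 again,
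$$\mathbb E\prod_if_i\big(U^{a,b}(0,0,t_i)\big)=\big\langle\psi,\ f_1e^{-(t_2-t_1)(\mathcal H-E)}f_2\cdots f_k\,\psi\big\rangle.\tag{19}$$
This is the assertion for $b>0$.

**Step 4: $b=0$.** Let $a>0$ and $b\downarrow0$. The quadratic forms of $\mathcal H=\mathcal H_b$ decrease to that of $\mathcal H_0$ on the common core $C_c^\infty(0,\infty)$. By monotone convergence of forms [Ka, Theorem VIII.3.11], $(\mathcal H_b+1)^{-1}$ increases strongly to $(\mathcal H_0+1)^{-1}$.

All these resolvents are compact. Dini's theorem on the weakly compact unit ball therefore gives convergence in norm. So the ground states, lowest eigenvalues and semigroups converge, and (19) passes to the limit. This completes the proof of Theorem 2. ∎

### 5.3 Proof of Theorem 1

For $d=2$, (2) reads $u(0)=4\sigma^2\delta^{-1}V_L^{1,0}(0)$, and $U^{a,0}(0)$ is exponential with rate $4\pi a$. This gives (i).

For $d=3$, (2) reads $u(0)=6\sigma^{4/3}\delta^{-1/3}V_L^{1,0}(0)$. The variable $(32\pi^2a)^{1/3}U^{a,0}(0)$ has density proportional to $\mathrm{Ai}(h-\omega)^2$. The functions $\mathrm{Ai}^2$ and $x\mathrm{Ai}^2$ have primitives
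$$x\mathrm{Ai}^2-\mathrm{Ai}'^2\qquad\text{and}\qquad\tfrac13\big(x^2\mathrm{Ai}^2-x\mathrm{Ai}'^2+\mathrm{Ai}\,\mathrm{Ai}'\big).$$
So the normalising constant is $\mathrm{Ai}'(-\omega)^2$ and the mean is $2\omega/3$. This gives (ii).

For (iii), let $u_t=2d\,v[s-1+t\delta]$ for $|t|<1$. Theorem 2 with $a=1-t$ gives
$$\mathbb Eu_t(0)/\mathbb Eu(0)\to(1-t)^{-(4-d)/d}.\tag{20}$$
Let $\mathcal D=\{u>0\}$. Given the masses, let $\tau(x)$ be the expected time for the walk from $x$ to leave $\mathcal D$. Take $0<t<1$.

By (1), the nonnegative function $u_t-u$ satisfies $-\Delta_1(u_t-u)\ge2dt\delta$ on $\mathcal D$. Optional stopping gives $t\delta\tau\le u_t-u$. In particular, $\tau$ is integrable and $-\Delta_1\tau=2d$ on $\mathcal D$.

The field $z=u-u_{-t}-(1+t)t\delta\tau$ is nonpositive off $\mathcal D$, and $-\Delta_1z\le-2dt^2\delta$ on $\mathcal D$. By Lemma 6(b), $z\le0$. Thus
$$\frac{u-u_{-t}}{t(1+t)}\le\delta\tau\le\frac{u_t-u}t.$$
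Take expectations, apply (20), and let $t\downarrow0$. ∎

## 6. Proof of Theorem 3

Following [BP2], we write the particle system as a divisible sandpile plus a martingale error whose variance is controlled by the odometer itself. Lemma 7 lets us do this over an infinite time horizon.

Give each site $y$ an independent stack of uniformly chosen neighbours $\iota_1(y),\iota_2(y),\dots$, the destinations of the successive steps from $y$. Let $I_{y,x}(k)$ count the entries equal to $x$ among the first $k$. The number $N_n(x)$ of steps from $x$ in the first $n$ rounds satisfies [BP2, Lemma 2.1]
$$N_0=0,\qquad N_{n+1}(x)=\Big(\eta(x)+\sum_{y\sim x}I_{y,x}(N_n(y))\Big)^+.\tag{21}$$
Each $N_n(x)$ has all moments, and $N_n\uparrow N$. Put
$$w_n=\frac{N_n}{2d},\qquad e_n(x)=\sum_{y\sim x}\big(I_{y,x}(N_n(y))-w_n(y)\big).$$
Since $N_n\le N_{n+1}$,
$$-\Delta_1w_n\le\eta+e_n\qquad\text{on }\{w_n>0\}.\tag{22}$$
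We may assume $q\ge16$. Let $K_n=\|w_n(0)\|_q<\infty$.

**Step 1: the error.** For finitely supported $f$, let $\bar f(y)$ be the average of $f$ over the neighbours of $y$. Then
$$\sum_xf(x)e_n(x)=\sum_y\sum_{j\le N_n(y)}\big(f(\iota_j(y))-\bar f(y)\big).$$
Only sites $y$ in a finite set $\Lambda$ contribute. Condition on $\eta$ and on the stacks outside $\Lambda$. Reveal the entries used in $\Lambda$ round by round, in a fixed order within each round.

By (21), the entries already revealed determine which entry comes next. So the summands are martingale differences, and a summand at $y$ is bounded by $2|\nabla f(y)|$. The inequalities of Burkholder and Minkowski give
$$\Big\|\sum_xf(x)e_n(x)\Big\|_{2q}\le C\Big\|\sum_yN_n(y)|\nabla f(y)|^2\Big\|_q^{1/2}\le CK_n^{1/2}|\nabla f|_2.\tag{23}$$
By Fatou's lemma this extends to summable $f$. By (12) and a union bound over the box,
$$[\Gamma_{R^{-2}}*e_n]_{2q,R}\le CK_n^{1/2}R^{d/(2q)}\sqrt{\log(2R)}\le CK_n^{1/2}R^{1/8}.$$

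Let $0<t\le\frac14$. Apply (14) and Lemma 7 to $\pm e_n$, with $r=2$, $\nu=\frac18$, $\ell=L$, $c=0$ and $\gamma=t\delta$. Since $\delta L^2=\sigma L^\alpha$ and $\alpha\ge\frac12$,
$$\big[v[\pm e_n-t\delta]\big]_{q,L}\le CK_n^{1/2}L^{1/8}+Ct^{-1}K_nL^{1/4-\alpha}\le Ct^{-1}L^{-1/8}(K_n+L^\alpha).\tag{24}$$

**Step 2: a uniform bound.** The field $z=w_n-v[\eta+2t\delta]-v[e_n-t\delta]$ is stationary, and it is integrable by (16) and (24). By (1) and (22), $-\Delta_1z\le-t\delta$ on $\{z>0\}$. Lemma 6(b) gives
$$w_n\le v[\eta+2t\delta]+v[e_n-t\delta].\tag{25}$$
Take $t=\frac14$. By (16) and (24),
$$K_n\le CL^\alpha+CL^{-1/8}K_n .$$
So for large $L$ we have $K_n\le CL^\alpha$, uniformly in $n$.

Hence $N$ is finite, and at each site $N_n=N$ for large $n$. Let $w$ and $e$ be the pointwise limits of $w_n$ and $e_n$. By Fatou's lemma, (23) holds for $e$, with $CL^\alpha$ in place of $K_n$. By (21), $-\Delta_1w\ge\eta+e$, with equality on $\{w>0\}$. Therefore the proofs of (24) and (25) apply to $w$ and $e$.

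**Step 3: conclusion.** Least action gives $v[\eta-t\delta]\le w+v[-e-t\delta]$. Together with (25), this yields
$$|w-v[\eta]|\le\big(v[\eta+2t\delta]-v[\eta-t\delta]\big)+v[e-t\delta]+v[-e-t\delta].$$
By convexity, the term in parentheses is at most $6t\,v[\eta+\delta/2]$. By (16) and (24),
$$\big[w-v[\eta]\big]_{q,L}\le C\,(t+t^{-1}L^{-1/8})\,L^\alpha .$$
Choose $t=L^{-1/16}$. Since $N-u=2d(w-v[\eta])$, this proves the estimate in Theorem 3. The remaining assertions follow from stationarity and Theorems 1 and 2. ∎
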